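# Markovian drifts of finite energy give strong solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak solution of $dX=b(t,X)\,dt+dW$ with $\int_0^T|b(t,X_t)|^2dt<\infty$ almost surely is strong, and that such solutions are pathwise unique. The drift is only assumed to be Borel. The theorem also holds for elliptic, locally Lipschitz diffusion coefficients, and in infinite dimensions. In particular, the theorem of Da Prato, Flandoli, Priola and Röckner on bounded measurable drifts in Hilbert space holds for every initial condition. For additive noise in $\mathbb R^d$ we find the sharp order at which the energy may diverge at time zero, and we prove a stability estimate that depends only on the energy. Finally, we solve the elliptic state-constrained control problem of De Angelis and Ekström in strong form, for arbitrary closed forbidden sets and nonnegative Borel costs.

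## 1. Introduction

Consider the equation
$$dX_t=\big(-\Lambda X_t+b(t,X_t)\big)dt+\sigma(t,X_t)\,dW_t,\qquad 0\le t\le T,\tag{1}$$
in one of two settings.

* **(F)** The state space is $\mathbb R^d$, $\Lambda=0$, and $W$ is $d'$-dimensional. The coefficients are Borel. For $x$ in any ball, uniformly in $t$, the matrix $\sigma$ is bounded and Lipschitz in $x$, and $\sigma\sigma^\top$ is uniformly positive definite.
* **(I)** The state space is $\mathbb R^{\mathbb N}$, $\sigma=I$, and $W$ is a sequence of independent Brownian motions. Here $\Lambda=\operatorname{diag}(\lambda_k)$ with arbitrary $\lambda_k\ge0$, and $b$ is Borel with values in $\ell^2$. The equation is read coordinatewise.

A solution is *strong* if it is adapted to the completed filtration of $(X_0,W)$. It has *finite energy* if
$$\int_0^T|b(t,X_t)|^2dt<\infty\quad\text{a.s.}\tag{2}$$

Condition (2) is the natural hypothesis of Girsanov's theorem. It is also what one knows a priori about an optimal feedback with quadratic cost. We show that it makes the solution strong.

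### Previous results

*Finite dimensions.* Strong well-posedness was proved for bounded drifts by Zvonkin and Veretennikov [1]. Krylov and Röckner [2] treated $b\in L^q_tL^p_x$ with $d/p+2/q<1$. Critical classes were treated by Beck, Flandoli, Gubinelli and Maurelli [3], Röckner and Zhao [4], Krylov [5], and Kinzebulatov and Madou [6]. Most recently, Luo and Zhao [7] treated $b$ and $\nabla\sigma$ with small form bounds. All these results require $b$ to lie in a prescribed function space.

Tsirelson [8] gave a bounded path-dependent drift with no strong solution. Markovian examples with additive noise, a unique weak solution and no strong solution were found by Hess-Childs and Rowan [9] and in [7].

*Infinite dimensions.* For bounded or locally bounded measurable drifts, Da Prato, Flandoli, Priola and Röckner [10] proved pathwise uniqueness for *almost every* initial point, with respect to a Gaussian measure. For general drifts in Hilbert space, results for every initial point assume a modulus of continuity; see [11] and its discussion of the measurable case.

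*Control.* For quadratic control with state constraints, Fuhrman [12] constructed optimal dynamics in weak form. De Angelis and Ekström [13] obtained strong ones in $\mathbb R^d$. They assume, among other things, continuity of the exponentiated value function and classical solvability of local boundary value problems.

### New results

**Theorem 1.** *In (F) and in (I), every weak solution of (1) with finite energy is strong. Two finite-energy solutions with the same Brownian motion and the same initial value are indistinguishable.*

**Corollary 2.** *Let $A\le0$ be a self-adjoint operator with an eigenbasis on a separable Hilbert space $\mathcal H$. Let $W$ be cylindrical, and suppose that $\int_0^te^{(t-s)A}dW_s$ is continuous in $\mathcal H$. Let $B:[0,T]\times\mathcal H\to\mathcal H$ be Borel and bounded on bounded sets. Then continuous mild solutions of*
$$dX=(AX+B(t,X))\,dt+dW$$
*are strong and pathwise unique for every initial condition. If $B$ is bounded, a solution exists.*

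**Corollary 3.** *Consider $dX=b(t,X)\,dt+dW$ in $\mathbb R^d$.*

*(a) Let $(\rho_t)$ be a narrowly continuous curve of probability measures with $\partial_t\rho+\operatorname{div}(b\rho)=\frac12\Delta\rho$ and $\iint|b|^2d\rho_t\,dt<\infty$. Then there is a strong solution with marginals $\rho_t$.*

*(b) If $b\in L^2([0,T]\times\mathbb R^d)$ is divergence-free, then for almost every starting point there is a unique finite-energy solution, and it is strong.*

Part (a) covers the Nelson diffusions constructed in weak form by Carlen [14]. It also covers every stationary distorted Brownian motion with $\sqrt\rho\in H^1$. The class in (b) is supercritical.

The next theorem allows infinite energy and gives a quantitative estimate.

**Theorem 4.** *Consider $dX=b(t,X)\,dt+dW$ in $\mathbb R^d$ on $[0,1]$, with a fixed starting point. There are constants $\kappa_d,C_d>0$, depending only on $d$, with the following properties.*

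*(a) Solutions satisfying*
$$\lim_{s\downarrow0}\ \mathbb E\Big(\frac1{\log(1/s)}\int_s^1|b(t,X_t)|^2dt-\kappa_d\Big)^+=0\tag{3}$$
*are strong, and are pathwise unique in this class. The statement is false with $1$ in place of $\kappa_d$.*

*(b) Let $X,X'$ be solutions with drifts $b,b'$ and the same $W$. Put*
$$H=1+\mathbb E\int_0^1\big(|b(t,X_t)|^2+|b'(t,X'_t)|^2\big)dt.$$
*If $0<\delta\le\frac12$ and $\mathbb E\int_0^1|b-b'|^2(t,X'_t)\,dt\le\delta^2$, then*
$$\sup_{t\le1}\mathbb P\big(|X_t-X'_t|>2\sqrt\delta\big)\le C_d\sqrt{H/\log(1/\delta)}.$$

For the control problem, take one of the following:

* $\mu,\sigma$ on $\mathbb R^d$, locally Lipschitz and of linear growth uniformly in $t$, with $\sigma$ as in (F);
* $\mu(x)=Ax$ and $\sigma=I$ on $\mathcal H$, as in Corollary 2.

Let $\mathcal D$ be any closed set in time-space, and let $f,g\ge0$ be Borel. A control $a$ is progressive for the Brownian filtration and drives $dX=(\mu+\sigma a)\,ds+\sigma\,dW$ from $X_t=x$. It is *admissible* if almost surely $(s,X_s)\notin\mathcal D$ for all $s\in[t,T]$. Let $v(t,x)$ be the infimum, over admissible controls, of
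$$J(a)=\mathbb E\Big[\int_t^T\big(f(s,X_s)+|a_s|^2\big)ds+g(X_T)\Big].$$
With $Z$ the uncontrolled process started at $(t,x)$, put
$$\Theta_{t,x}=e^{-\frac12\int_t^Tf(s,Z_s)ds-\frac12g(Z_T)}\,1_{\{(s,Z_s)\notin\mathcal D\ \forall s\in[t,T]\}},\qquad u(t,x)=\mathbb E\,\Theta_{t,x},$$
$$\alpha^*(t,x)=\frac1{u(t,x)}\lim_{j\to\infty}j\,\mathbb E\big[\Theta_{t,x}(W_{t+1/j}-W_t)\big].$$
Set $\alpha^*=0$ wherever this expression is undefined.

**Theorem 5.** *We have $v=-2\log u$ everywhere. If $u(t,x)>0$, the equation $dX=(\mu+\sigma\alpha^*)(s,X)\,ds+\sigma\,dW$, $X_t=x$, has a unique finite-energy solution $X^*$, and it is strong. The process $\alpha^*(s,X^*_s)$ is the unique optimal control.*

*Scope.* The critical results cited above allow some starting points with infinite energy, and [5, 7] allow rougher $\sigma$. They are therefore not contained in Theorem 1. Likewise, [13] allows some degenerate $\sigma$. Section 7 shows that neither ellipticity nor the exponent 2 can be dropped from Theorem 1.

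### Method

For smooth $b$ we bound the Malliavin derivative of the solution by one exponential moment of the energy (Section 2). Every Borel drift has this exponential moment after it is cut off on a set that finite-energy paths rarely visit (Section 3). Smoothing on Wiener space then gives Theorem 1 (Section 4).

Malliavin bounds were used to construct strong solutions in [15, 4]. Parabolic equations for moments of gradients come from [3]; see also [7]. The new ingredient in our estimate is a Feynman–Kac weight, which absorbs the drift and gives a dimension-free bound in (I). The cut-off is in the spirit of the approximation of smooth measures by Kato measures [16], and the smoothing is related to [17].

## 2. The estimate for smooth drifts

In Sections 2 and 3 we work in one of two *model cases*:

* (I) with $X_0=0$;
* **(T)**, which is (F) on a flat torus $\mathbb T^d$ with $X_0$ deterministic.

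Let $Z$ solve (1) with $b=0$. Write $\sigma^+=\sigma^\top(\sigma\sigma^\top)^{-1}$ and
$$\|b\|_Z^2=\int_0^T|b(t,Z_t)|^2dt,\qquad \mathcal N(b)=\mathbb E\exp\big(K\|b\|_Z^2\big).$$
The constant $K\ge\max(1,6\|\sigma^+\|_\infty^2)$ is fixed below.

Fix a test function $\varphi\in C_b^\infty$ of finitely many coordinates. In (T), call $b$ *regular* if $b\in C_c^\infty((0,T)\times\mathbb T^d;\mathbb R^d)$. In (I), call $b$ regular if $b\in C_c^\infty((0,T)\times\mathbb R^N;\mathbb R^N)$ for some $N$ such that $\varphi$ depends only on the first $N$ coordinates. For regular $b$, equation (1) has a unique strong solution, and we write $\varphi(X_T)=F_b(W)$.

Let $P_\varepsilon F(w)=\mathbb EF(e^{-\varepsilon}w+\sqrt{1-e^{-2\varepsilon}}\,W)$ be the Ornstein–Uhlenbeck semigroup on Wiener space.

**Proposition 6.** *There are constants $K$ and $C$ such that, for all regular $b$ and all $\varepsilon>0$,*
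$$\|F_b-P_\varepsilon F_b\|_{L^2}^2\le C\varepsilon\,\mathcal N(b).$$

We begin with what is common to the two cases, assuming for now that $\sigma$ is smooth in $x$. Write $\mathcal N=\mathcal N(b)$. Let $X^{t,x}$ be the flow, and define the symmetric matrix
$$M(t,x)=\mathbb E\big[\nabla_x\big(\varphi(X_T^{t,x})\big)\otimes\nabla_x\big(\varphi(X_T^{t,x})\big)\big].$$
The Malliavin derivative satisfies
$$m(t):=\mathbb E|D_tF_b|^2=\mathbb E\operatorname{tr}(\sigma\sigma^\top M)(t,X_t).$$
Since $(1-e^{-n\varepsilon})^2\le n\varepsilon$, the chaos expansion gives
$$\|F_b-P_\varepsilon F_b\|_{L^2}^2\le\varepsilon\int_0^Tm(t)\,dt.$$
It is therefore enough to prove
$$m(t)\le C\mathcal N\,t^{-1/8}.\tag{4}$$

Let $\mathcal E_t$ be the stochastic exponential of $\int(\sigma^+b)(s,Z_s)\cdot dW_s$. By Cauchy–Schwarz,
$$\mathbb E\,\mathcal E_T^2\le\big(\mathbb E\exp(6\|\sigma^+b\|_Z^2)\big)^{1/2}\le\mathcal N^{1/2}.\tag{5}$$
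Below, $|\cdot|$ is the Hilbert–Schmidt norm of a tensor, $B_{ki}=\partial_ib_k$, and repeated indices are summed.

### 2.1. Proof in case (I)

We work in $\mathbb R^N$ and take $K=201$. The generator of $Z$ is $L=\frac12\Delta-\Lambda x\cdot\nabla$. The law of $Z_t$ is the centred Gaussian measure $\gamma_t$ with covariance $Q_t=\int_0^te^{-2s\Lambda}ds$, and
$$Q_t^{-1}\le2\Lambda+t^{-1}.$$

Write $\|\cdot\|$ for the norm of $L^2(\gamma_t)$. Let $\nabla^*V=Q_t^{-1}x\cdot V-\operatorname{div}V$, applied column by column to matrices. The Gaussian identity
$$\|\nabla^*V\|^2=\int\big(V\cdot Q_t^{-1}V+\partial_iV_j\,\partial_jV_i\big)d\gamma_t$$
gives, for a matrix field $S$,
$$\|\nabla^*S\|^2\le\|\nabla S\|^2+2\|\Lambda^{1/2}S\|^2+t^{-1}\|S\|^2.\tag{6}$$
With $\tilde L=\frac12\Delta+(\Lambda-Q_t^{-1})x\cdot\nabla$, integration by parts gives
$$\frac d{dt}\int G\psi\,d\gamma_t=\int\big[\psi\,(\partial_t+L)G+G\,(\partial_t-\tilde L)\psi\big]d\gamma_t.\tag{7}$$

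Define $\psi$ and $r$ by
$$(\partial_t-\tilde L)\psi=K|b|^2\psi,\qquad(\partial_t-\tilde L)r=\nabla^*(br),$$
with $\psi=r=1$ on an initial time interval where $b$ vanishes. By the Feynman–Kac formula, $\psi\ge1$, and both functions are smooth and bounded with bounded spatial derivatives. The same regularity holds for $M$. This justifies the integrations by parts below. Testing (7) with solutions of the backward equations shows that $\int\psi\,d\gamma_T=\mathcal N$ and that $X_t$ has law $r\gamma_t$.

The backward Kolmogorov equation for the flow and its derivative is
$$(\partial_t+L+b\cdot\nabla)M=\Lambda M+M\Lambda-B^\top M-MB.\tag{8}$$

**Step 1: a weighted energy estimate.** Put $w=\sqrt\psi\ge1$ and $q=\nabla\log w$. Then
$$(\partial_t-\tilde L)w=\tfrac12\big(|q|^2+K|b|^2\big)w.$$
Define
$$y=\int|M|^2w\,d\gamma_t,\qquad \mathsf R=\int|b|^2|M|^2w\,d\gamma_t,$$
$$\mathsf D=\int\Big(|\nabla M|^2+4|\Lambda^{1/2}M|^2+\tfrac12|q|^2|M|^2\Big)w\,d\gamma_t.$$
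By (7) and (8),
$$y'=\mathsf D+\tfrac K2\mathsf R-2\int\langle M,b\cdot\nabla M\rangle w\,d\gamma_t-4\int\operatorname{tr}(M^2B)\,w\,d\gamma_t.$$

The first integral is at most $\sqrt{\mathsf D\mathsf R}$ in absolute value. For the second, put $S=\sqrt w\,M$. Then $\|\nabla S\|^2\le2\mathsf D$, and (6) gives $\|\nabla^*S\|^2\le2\mathsf D+y/t$. Moreover,
$$\int S_{ij}S_{jk}\,\partial_ib_k\,d\gamma_t=\int\big[(\nabla^*S)\cdot Sb-S_{ij}(\partial_iS_{jk})b_k\big]d\gamma_t.$$
This is at most $2\sqrt{(2\mathsf D+y/t)\mathsf R}$ in absolute value. Using $10\sqrt{\alpha\beta}\le\alpha/4+100\beta$, we get
$$y'\ge\mathsf D+\tfrac K2\mathsf R-10\sqrt{(2\mathsf D+y/t)\mathsf R}\ge\tfrac12(\mathsf D+\mathsf R)-\frac y{4t}.$$

Thus $(t^{1/4}y)'\ge\frac12t^{1/4}(\mathsf D+\mathsf R)$. Also $y(T)\le\|\nabla\varphi\|_\infty^4\mathcal N^{1/2}$. It follows that
$$\int_t^T\Big(\mathsf D+\mathsf R+\frac ys\Big)ds\le6\,(T/t)^{1/4}\,\|\nabla\varphi\|_\infty^4\,\mathcal N^{1/2}.\tag{9}$$

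**Step 2: the density.** We have $r(t,Z_t)=\mathbb E[\mathcal E_t\mid Z_t]$. Jensen's inequality, Itô's isometry and (5) give
$$\int_0^T\|br\|^2dt\le\mathbb E\,\mathcal E_T^2-1\le\mathcal N^{1/2}.$$
By (7),
$$\frac d{dt}\|r\|^2=-\|\nabla r\|^2+2\int rb\cdot\nabla r\,d\gamma_t\le-\tfrac12\|\nabla r\|^2+2\|br\|^2.$$
Since $\|r\|\ge1$, with equality for small $t$, we obtain
$$\int_0^T\big(\|br\|^2+\|\nabla r\|^2\big)dt\le5\,\mathcal N^{1/2}.\tag{10}$$

**Step 3: the trace.** By (8) and $\operatorname{tr}(\Lambda M)\ge0$,
$$-m'\le2\int rM_{ik}\,\partial_ib_k\,d\gamma_t=2\int\big(rb\cdot\nabla^*M-b\cdot M\nabla r\big)d\gamma_t.$$
Since $w\ge1$, (6) gives $\|\nabla^*M\|^2\le\mathsf D+y/t$. Hence
$$-m'\le2\big(\mathsf D+\mathsf R+y/t\big)^{1/2}\big(\|br\|^2+\|\nabla r\|^2\big)^{1/2}.$$
Integrating over $[t,T]$ and using (9) and (10), we find
$$m(t)\le12\,\|\nabla\varphi\|_\infty^2\,(T/t)^{1/8}\,\mathcal N^{1/2}.$$
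This proves (4), with a constant independent of $N$ and $\Lambda$. ∎

### 2.2. Proof in case (T)

First let $\sigma$ be smooth in $x$ and piecewise constant in $t$. Put $a=\sigma\sigma^\top$, $L=\frac12a_{ij}\partial_i\partial_j$ and $c_i=\frac12\partial_ja_{ij}$. Constants will depend on $\sigma$ only through bounds on $\sigma$, $\nabla\sigma$ and $a^{-1}$.

The Kolmogorov equation is now
$$(\partial_t+L+b\cdot\nabla)M=-B^\top M-MB-\mathcal R.$$
Here, with $\sigma_l$ the columns of $\sigma$ and $\Sigma_l$ their Jacobian matrices,
$$\mathcal R=\Sigma_l^\top M\Sigma_l+\Sigma_l^\top(\sigma_l\cdot\nabla M)+(\sigma_l\cdot\nabla M)\Sigma_l.$$
In particular $|\mathcal R|\le C(|M|+|\nabla M|)$.

Let $p_t$ be the density of $Z_t$. Since $L=\frac12\operatorname{div}(a\nabla)-c\cdot\nabla$ with $c$ bounded, Aronson's estimate [18] gives $0<p_t\le Ct^{-d/2}$. Let $\psi$ solve
$$\partial_t\psi=L^*\psi+K|b|^2\psi$$
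from the Dirac mass at $X_0$. For $t>0$ it is smooth in $x$, with $\psi\ge p$ and $\int\psi_T\,dx=\mathcal N$.

Put $\theta=1-\frac1{2d}$, $w=\psi^\theta$ and $q=\nabla\log w$. The chain rule gives
$$\partial_tw=L^*w+\Big(\frac{1-\theta}{2\theta}\,q\cdot aq+\theta K|b|^2-(1-\theta)\operatorname{div}c\Big)w.$$
With Lebesgue integrals, define
$$y=\int|M|^2w,\qquad\mathsf R=\int|b|^2|M|^2w,\qquad\mathsf D=\int\big(|\nabla M|^2+|q|^2|M|^2\big)w.$$

Two terms in $y'$ contain derivatives of $b$ or $c$. Integrating them by parts gives
$$\Big|\int\operatorname{tr}(M^2B)\,w\Big|=\Big|\int b_k\,\partial_i\big((M^2)_{ik}w\big)\Big|\le C\sqrt{\mathsf D\mathsf R},$$
$$\Big|\int(\operatorname{div}c)\,|M|^2w\Big|\le C\sqrt{\mathsf Dy}.$$
Therefore
$$y'\ge c_0\mathsf D+\theta K\mathsf R-C\sqrt{\mathsf D}\,\big(\sqrt{\mathsf R}+\sqrt y\big)-Cy,$$
where $c_0>0$ and $C$ do not depend on $K$ or $b$. For $K$ large, Young's inequality gives $y'\ge-Cy$. Hence $y(t)\le Cy(T)\le C\mathcal N$.

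Let $\rho_t$ be the density of $X_t$. By Jensen's inequality and (5), $\int\rho_t^2/p_t\le\mathcal N^{1/2}$. So
$$m(t)\le C\int|M|\rho_t\le Cy^{1/2}\Big(\|p_t\|_\infty^{1-\theta}\int\frac{\rho_t^2}{p_t}\Big)^{1/2}\le C\mathcal N\,t^{-1/8}.$$

For general $\sigma$, approximate $t\mapsto\sigma(t,\cdot)$ in $L^2(0,T;C(\mathbb T^d))$ by step functions with values in its range, and then mollify in $x$. This preserves the bounds up to a factor 2. For fixed regular $b$, stability of Lipschitz equations shows that $F_b$ converges in $L^2$ and that $\mathcal N(b)$ converges. The inequality of Proposition 6 therefore passes to the limit. ∎

## 3. Approximating an arbitrary Borel drift

**Lemma 7.** *For every Borel drift $b$ there are regular drifts $b_n$ such that*
$$\mathbb P\Big(\|b\|_Z<\infty,\ \ \mathcal N(b_n)\,\|b-b_n\|_Z^2>n^{-2}\Big)\le\frac3n.$$

*Proof.* Fix $n$ and put $V=|b|^2$. Time integrals are taken along $Z$, and $\mathbb E_{t,x}$ refers to $Z_t=x$.

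**Step 1: a bounded potential.** Let $U(t,x)=\mathbb E_{t,x}\exp(-\int_t^TV)$. Along every path,
$$\int_t^TV(s,Z_s)\exp\Big(-\int_s^TV\Big)ds\le1,$$
even if $\int_t^TV=\infty$. The Markov property gives $\mathbb E_{t,x}\int_t^TVU\le1$. So $V_\eta=V1_{\{U\ge\eta\}}$ satisfies
$$\mathbb E_{t,x}\int_t^TV_\eta\le1/\eta\qquad\text{for all }(t,x).\tag{11}$$

The martingale $\Pi_t=\mathbb E[\exp(-\|b\|_Z^2)\mid\mathcal F_t]$ satisfies $\Pi_t\le U(t,Z_t)$. It is nonnegative, so $\inf_t\Pi_t>0$ almost surely on $\{\Pi_T>0\}=\{\|b\|_Z<\infty\}$. Choose $\eta>0$ such that
$$\mathbb P\big(\|b\|_Z<\infty,\ \inf_t\Pi_t<\eta\big)\le1/n.$$

**Step 2: a small potential.** Divide $[0,T)$ into $l$ equal half-open intervals. Let $\bar t$ be the right endpoint of the interval containing $t$, and put
$$U_l(t,x)=\mathbb E_{t,x}\int_t^{\bar t}V_\eta.$$
Let $\omega_l$ be the largest of the integrals of $V_\eta$ over the $l$ intervals. By (11) and dominated convergence, $\mathbb E\omega_l\to0$. Also $U_l(t,Z_t)\le\mathbb E[\omega_l\mid\mathcal F_t]$. By Doob's inequality we can choose $l$ such that
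$$\mathbb P\Big(\sup_t\mathbb E[\omega_l\mid\mathcal F_t]>\frac1{2K}\Big)\le\frac1n.$$

Set $\Gamma=\{U\ge\eta,\ U_l\le1/(2K)\}$ and $\bar b=b1_\Gamma$. Fubini's theorem and the choices of $\eta$ and $l$ give
$$\mathbb P\big(\|b\|_Z<\infty,\ \|b-\bar b\|_Z\ne0\big)\le2/n.\tag{12}$$

We now use Khasminskii's expansion. For $k\ge1$,
$$\mathbb E_{t,x}\int_{t<s_1<\dots<s_k<\bar t}\ \prod_{i=1}^k(V1_\Gamma)(s_i,Z_{s_i})\,ds\le\eta^{-1}(2K)^{1-k}.$$
To see this, integrate out $s_k,\dots,s_2$ in turn. Each integration starts from a point of $\Gamma$, so it contributes at most $1/(2K)$. The last integration is bounded by (11).

Summing over $k$ gives $\mathbb E_{t,x}\exp(K\int_t^{\bar t}|\bar b|^2)\le1+2K/\eta$ for all $(t,x)$. By the Markov property,
$$\mathcal N(\bar b)\le(1+2K/\eta)^l<\infty.$$

**Step 3: smoothing.** We claim that there are regular $c_j$ with $\|c_j-\bar b\|_Z\to0$ in probability and $\mathcal N(c_j)\to\mathcal N(\bar b)$.

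Truncating $\bar b$, and projecting it onto finitely many components, does not increase $|\bar b|$. By dominated convergence we may therefore assume that $\bar b$ is bounded and has finitely many nonzero components.

Such a drift is a limit in $L^2(dt\,\mathbb P(Z_t\in dx))$ of uniformly bounded regular drifts. Indeed, take conditional expectations given $t$ and finitely many coordinates, apply Lusin's theorem, and mollify. Bounded convergence proves the claim.

Take $b_n=c_j$ with $j$ large, and use (12). ∎

## 4. Proof of Theorem 1 and its corollaries

For a progressive process $h$, write $\|h\|^2=\int_0^T|h_t|^2dt$ and $W^h=W+\int_0^\cdot h_t\,dt$. We use two standard facts.

First, on $\{\|h\|\le c\}$, the process $W^h$ agrees with the process whose shift is stopped when its energy exceeds $c^2$. By Girsanov's theorem, the latter is a Brownian motion under an equivalent measure $\tilde{\mathbb P}$ with $\tilde{\mathbb E}(d\mathbb P/d\tilde{\mathbb P})^2\le e^{c^2}$. Hence
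$$\mathbb E\big[|G(W^h)|;\ \|h\|\le c\big]\le e^{c^2/2}\|G\|_{L^2}.\tag{13}$$
If $\|h\|<\infty$ almost surely, the same change of measure shows that almost sure identities for Brownian motion also hold for $W^h$. In particular, the solution of a Lipschitz equation driven by $W^h$ is the usual solution map evaluated at $W^h$.

Second, for bounded Borel $F$ and every path $w$, the Cameron–Martin formula and Pinsker's inequality give
$$\Big|P_\varepsilon F\Big(w+\int_0^\cdot h_t\,dt\Big)-P_\varepsilon F(w)\Big|\le\|F\|_\infty\,\varepsilon^{-1/2}\|h\|.\tag{14}$$

**Proposition 8.** *In a model case, fix a Borel drift $b$ and a test function $\varphi$. There are Borel functionals $G_n$ with the following property. Suppose that $X$ has the given initial value and satisfies*
$$dX=(-\Lambda X+\beta_t)\,dt+\sigma(t,X)\,dW,$$
*where $\beta$ is progressive and $\|\beta\|<\infty$ almost surely. Then $G_n(W)\to\varphi(X_T)$ in probability on the event*
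$$\Omega_0=\{\beta_t=b(t,X_t)\text{ for a.e. }t\le T\}.$$

*Proof.* Take $b_n$ from Lemma 7, and put
$$F_n=F_{b_n},\qquad\varepsilon_n=\frac1{n\,\mathcal N(b_n)},\qquad G_n=P_{\varepsilon_n}F_n.$$
Proposition 6 gives $\|F_n-G_n\|_{L^2}^2\le C/n$.

Let $h_n(t)=\sigma^+(t,X_t)(\beta_t-b_n(t,X_t))$. Then $X$ solves the equation with drift $b_n$ driven by $W^{h_n}$. So $\varphi(X_T)=F_n(W^{h_n})$, and (14) gives
$$|\varphi(X_T)-G_n(W)|\le|F_n-G_n|(W^{h_n})+\|\varphi\|_\infty\,\varepsilon_n^{-1/2}\|h_n\|.\tag{15}$$

By (13) with $h=\sigma^+\beta$, the law of $X$ is absolutely continuous with respect to that of $Z$. The exceptional sets of paths in Lemma 7 therefore have probability tending to zero for $X$ as well. On $\Omega_0$, outside these sets,
$$\varepsilon_n^{-1}\|h_n\|^2\le Cn\,\mathcal N(b_n)\,\|b-b_n\|_X^2\le C/n.$$
So the last term of (15) tends to zero in probability on $\Omega_0$, and so does $\|h_n\|$. By (13) with $c=1$, the first term also tends to zero in probability on $\Omega_0$. ∎

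**Proof of Theorem 1.** Suppose first that $X_0=x$ is deterministic.

In (I), subtract $e^{-t\Lambda}x$ from $X_t$ to reduce to $x=0$. Apply Proposition 8 with $\varphi=\arctan x_k$. Then $\arctan X_T^k$ is the limit in probability of functionals of $W|_{[0,T]}$, and these functionals do not depend on the solution.

In (F), fix $R>|x|$. Let $\pi$ act on each coordinate by the $4R$-periodic triangle wave that is the identity on $[-R,R]$. The coefficients $\sigma(t,\pi(\cdot))$ and $b(t,\pi(\cdot))$ define a case (T).

Let $\tau_R$ be the exit time of $X$ from $(-R,R)^d$. After $\tau_R$, continue $X$ with zero drift and the periodic diffusion coefficient. Apply Proposition 8 to this process, with a periodic $\varphi$ equal to $x_k$ on the cube. We get functionals $G_n^R$, independent of the solution, with $G_n^R(W)\to X_T^k$ in probability on $\{\tau_R>T\}$. Now let $R\to\infty$.

In both settings, $X_T$ is measurable with respect to the completion of $\sigma(W_s:s\le T)$, and two solutions agree at time $T$. The same holds at every earlier time, and paths are continuous.

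For random $X_0$, condition on $X_0$. This gives pathwise uniqueness. It also shows that the conditional law of $X_t$ given $(X_0,W|_{[0,t]})$ is a Dirac mass. ∎

A strong solution is an adapted functional of $(X_0,W)$. It can therefore be realised on any probability space carrying these variables.

**Proof of Corollary 2.** Use the eigenbasis to identify $\mathcal H$ with the Borel set $\ell^2\subset\mathbb R^{\mathbb N}$, and extend $B$ by zero. The coordinates of a mild solution solve (1). Its paths are bounded in $\mathcal H$, so (2) holds and Theorem 1 applies. For bounded $B$, Girsanov's theorem gives a weak solution. ∎

**Proof of Corollary 3.** (a) The superposition principle [19] states that a narrowly continuous probability solution with $\iint|b|\,d\rho_t\,dt<\infty$ is the family of marginals of a weak solution. Here that solution has finite energy, so Theorem 1 applies.

(b) Mollify $b$ to get smooth divergence-free $b_n\to b$ in $L^2$. Start the corresponding diffusions from the standard Gaussian law. Their densities are at most 1, by the maximum principle. Their expected energies are therefore at most $\|b\|_{L^2}^2$, so their laws are tight.

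Along a subsequence the laws converge, and the densities converge weakly-$*$ in $L^\infty$. The limit satisfies the hypotheses of (a). Condition the resulting solution on $X_0$ and apply Theorem 1. ∎

## 5. Proof of Theorem 4

We may assume that the starting point is $0$. The proof combines a logarithmic functional, as in Crippa and De Lellis [20], with the entropy of the two-point motion. A related identity between Fisher information and Lyapunov exponents appears in [21].

For a density $m$ on $\mathbb R^n$, put $S=-\int m\log m$ and $I=\int|\nabla m|^2/m$. Stam's inequality states that $I\ge2\pi e\,n\exp(-2S/n)$. We also use the following standard entropy balance (cf. [22]).

**Lemma 9.** *Let $d\xi=c(t,\xi)\,dt+dW$ on $[s,1]$, with $\mathbb E|\xi_s|^2+\mathbb E\int_s^1|c(t,\xi_t)|^2dt<\infty$. For $t>s$, $\xi_t$ has a density $m_t$. On $(s,1]$, $I$ is locally integrable, $S$ is locally absolutely continuous, and*
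$$S'=\tfrac12I-\mathbb E\big[(c\cdot\nabla\log m)(t,\xi_t)\big].$$

*Proof.* Let $\tilde W$ be an independent Brownian motion, and let $m^\eta_t$ be the density of $\xi_t+\tilde W_\eta$. Differentiating its entropy gives
$$S_\eta'=\tfrac12I_\eta-\mathbb E\big[c(t,\xi_t)\cdot\nabla\log m_t^\eta(\xi_t+\tilde W_\eta)\big]\ge\tfrac14I_\eta-\mathbb E|c|^2.$$
By Stam's inequality, $S_\eta$ is bounded below on $[s',1]$ for each $s'>s$, uniformly in $\eta\le1$. The second moment bounds it above. So $\int_{s'}^1I_\eta\,dt$ is bounded.

As $\eta\downarrow0$, we have $S_\eta\downarrow S$ and $I_\eta\uparrow I$. For almost every $t$,
$$\nabla\log m_t^\eta(\xi_t+\tilde W_\eta)=\mathbb E\big[\nabla\log m_t(\xi_t)\mid\xi_t+\tilde W_\eta\big]\to\nabla\log m_t(\xi_t)$$
in $L^2$, by martingale convergence. We can therefore pass to the limit in the integrated identity. ∎

Fix $0<\delta\le\frac12$, and put $s=\delta^4$ and $\mathsf L=\log(1/\delta)$. Let
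$$W'=\varrho W+\sqrt{1-\varrho^2}\,\tilde W,\qquad\varrho=1-\delta^2/2,$$
where $(W,\tilde W)$ is a Brownian motion in $\mathbb R^{2d}$ for the underlying filtration.

**Proposition 10.** *Let $dX=b(t,X)\,dt+dW$ and $dY=b'(t,Y)\,dt+dW'$. Suppose that $H\ge1$ and*
$$\mathbb E\int_s^1\big(|b(t,X_t)|^2+|b'(t,Y_t)|^2\big)dt\le H,\qquad\mathbb E\int_s^1|b-b'|^2(t,Y_t)\,dt\le\delta^2,$$
$$\sup_{t\le s}\mathbb E\big(|X_t|^2+|Y_t|^2\big)\le H\delta^2.$$
*Then $\mathbb P(|X_t-Y_t|>\sqrt\delta)\le C_d\sqrt{H/\mathsf L}$ for all $t\le1$.*

*Proof.* Put $z=(X+Y)/2$ and $r=X-Y$. Their noises are independent, with variance rates $1-\delta^2/4$ and $\delta^2$. Define
$$\ell(t)=\tfrac12\,\mathbb E\log\big(1+|r_t|^2/\delta^2\big),\qquad k(t)=\mathbb E\big(|b(X_t)|^2+|b'(Y_t)|^2+|b(Y_t)|^2\big).$$
The hypotheses give $\int_s^1k\le4H$ and $\mathbb E|z_t|^2\le CH$. For $t\le2s$ they also give $\ell(t)\le\mathbb E|r_t|/\delta\le C\sqrt H$.

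Let $m$ be the density of $(z,r)$, and let $I_z,I_r$ be its Fisher informations in the two variables. Let $S$ be the entropy of $(z,r/\delta)$.

**Step 1: $\ell$ controls $I_z$.** In the original variables $(x,y)$ we have $\nabla_z=\nabla_x+\nabla_y$. Also
$$\mathbb E[b(X)\cdot\nabla_y\log m]=\mathbb E[b'(Y)\cdot\nabla_x\log m]=0.$$
After rescaling, Lemma 9 therefore gives
$$S'=\tfrac12\big(1-\tfrac{\delta^2}4\big)I_z+\tfrac{\delta^2}2I_r-\mathbb E\big[(b(X)+b'(Y))\cdot\nabla_z\log m\big]\ge\tfrac18\big(I_z+\delta^2I_r\big)-4k.\tag{16}$$

By Stam's inequality, $\hat S=S+4\int_s^tk$ satisfies $(\exp(\hat S/d))'\ge1$. Hence $S(2s)\ge-4d\mathsf L-16H$.

Comparing the law of $(z,r/\delta)$ with the density proportional to $e^{-|z|^2}(1+|r|^2)^{-(d+1)/2}$ gives $S(t)\le CH+(d+1)\ell(t)$. Integrating (16), we obtain
$$\int_{2s}^tI_z\le C\big(H+\mathsf L+\ell(t)\big).\tag{17}$$

**Step 2: $I_z$ controls $\ell$.** Put $\Phi(r)=r/(\delta^2+|r|^2)$. Itô's formula gives
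$$\ell'\le\mathbb E\big[\Phi(r)\cdot(b(X)-b(Y))\big]+\delta^{-1}\mathbb E|b-b'|(Y)+d/2.$$
With $m_\pm(x,r)=m(x\pm r/2,r)$, the first term equals
$$\iint\Phi(r)\cdot b(x)\,\big(\sqrt{m_-}-\sqrt{m_+}\big)\big(\sqrt{m_-}+\sqrt{m_+}\big)\,dx\,dr.$$

We have $|r||\Phi(r)|\le1$. For each $r$,
$$\|\sqrt{m_-}-\sqrt{m_+}\|_{L^2(dx)}\le|r|\,\|\nabla_z\sqrt m\|_{L^2(dz)}.$$
Moreover $\iint|b(x)|^2(m_-+m_+)\,dx\,dr\le k$. By Cauchy–Schwarz, the first term is at most $\sqrt{kI_z}$.

Integrating and using (17), we get $\ell(t)\le C\sqrt{H(H+\mathsf L+\ell(t))}$. Hence
$$\ell(t)\le C\big(H+\sqrt{H\mathsf L}\big).$$
Finally, $\mathbb P(|r_t|>\sqrt\delta)\le\min(1,2\ell(t)/\mathsf L)$, which proves the proposition. ∎

**Proof of Theorem 4.** Given $(X,X',W)$, adjoin an independent $\tilde W$. Sample $Y$ from the conditional law of $X'$ given $W$, evaluated at $W'$. As in the Yamada–Watanabe construction, $(W,\tilde W)$ is Brownian in the joint filtration, and $(Y,W')$ has the law of $(X',W)$.

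(b) Apply Proposition 10 to $(X,Y)$ and to $(X',Y)$, with $C_dH$ in place of $H$. Then use the triangle inequality.

(a) Let $X$ and $X'$ have the same drift and satisfy (3). Summing over dyadic time intervals gives $\mathbb E|X_t|^2=O(t\log(1/t))$ as $t\downarrow0$, and likewise for $X'$. For small $\delta$, Proposition 10 therefore applies to both pairs with $H=9\kappa_d\mathsf L$. Letting $\delta\to0$, and choosing $\kappa_d$ small, we get
$$\mathbb P(X_t\ne X'_t)\le6C_d\sqrt{\kappa_d}\le\tfrac12\qquad\text{for all }t.\tag{18}$$

By Theorem 1, solutions that agree at a time $t>0$ agree afterwards. Thus, up to null sets, the events $\{X_{1/n}\ne X'_{1/n}\}$ increase to $\Omega_1=\{X\not\equiv X'\}$, and $\Omega_1\in\mathcal F_{0+}$.

Suppose that $\mathbb P(\Omega_1)>0$. Under $\mathbb P(\cdot\mid\Omega_1)$, $W$ is still a Brownian motion and (3) still holds. But $\mathbb P(X_{1/n}\ne X'_{1/n}\mid\Omega_1)\to1$, which contradicts (18).

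This proves pathwise uniqueness. Applying it to two copies that are conditionally independent given $W$ shows that solutions are strong. The failure for the constant 1 is shown in Section 7. ∎

## 6. Proof of Theorem 5

We may start at time $0$. Write $\Theta=\Theta_{0,x}$ and $u_0=u(0,x)$.

**The feedback.** By martingale representation,
$$N_s:=\mathbb E[\Theta\mid\mathcal F_s]=u_0+\int_0^s\zeta\cdot dW,\qquad\mathbb E\|\zeta\|^2<\infty.$$
Let $R_s$ be $\exp(-\frac12\int_0^sf)$ times the indicator that $\mathcal D$ is avoided on $[0,s]$. The Markov property gives $N_s=R_su(s,Z_s)$. Together with Itô's isometry, it also gives
$$j\,\mathbb E\Big[\int_s^{s+1/j}\zeta_r\,dr\ \Big|\ \mathcal F_s\Big]=R_s\,j\,\mathbb E\big[\Theta_{s,y}(W_{s+1/j}-W_s)\big]\Big|_{y=Z_s}.$$

The left side tends to $\zeta_s$ for almost every $(s,\omega)$. This follows from Lebesgue's differentiation theorem and conditional dominated convergence, since the maximal function of $|\zeta|$ in time is square integrable. Therefore $\zeta_s=N_s\alpha^*(s,Z_s)$ almost everywhere on $\{N_s>0\}$.

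On $\{\Theta>0\}$ we have $\inf_sN_s>0$. On this event, $\|\alpha^*\|_Z<\infty$ and
$$\log N_s=\log u_0+\int_0^s\alpha^*\cdot dW-\frac12\int_0^s|\alpha^*|^2dr.\tag{19}$$

**Lower bound.** Let $a$ be admissible with $J(a)<\infty$. The controlled process is $X=Z(W^a)$, and $\Theta(W^a)>0$ almost surely. By (13), $u_0>0$. In particular, $v(0,x)=\infty$ when $u_0=0$.

Put $h_s=a_s-\alpha^*(s,X_s)$. Evaluating (19) at $W^a$ gives
$$\Xi:=-2\log\Theta(W^a)+\|a\|^2+2\int_0^Ta\cdot dW+2\log u_0=\|h\|^2+2\int_0^Th\cdot dW.$$
The first expression shows that $\mathbb E\Xi=J(a)+2\log u_0$. The second shows that $e^{-\Xi/2}$ is a stochastic exponential, so its mean is at most 1. Jensen's inequality gives $J(a)\ge-2\log u_0$.

If equality holds, then $\Xi=0$ almost surely. The stochastic exponential is then identically 1, so $h=0$. Every optimal process is thus a finite-energy solution of the closed-loop equation. By Theorem 1 there is at most one.

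**Attainment.** Let $u_0>0$ and $d\mathbb P^*=u_0^{-1}\Theta\,d\mathbb P$. By Girsanov's theorem,
$$W^*=W-\int_0^\cdot\alpha^*(s,Z_s)\,ds$$
is a $\mathbb P^*$-Brownian motion. The pair $(Z,W^*)$ is a finite-energy solution of the closed-loop equation, and it avoids $\mathcal D$. By Theorem 1 it is strong. It therefore defines an admissible control on the original space.

By (19),
$$\log(N_s/u_0)=\int_0^s\alpha^*\cdot dW^*+\frac12\int_0^s|\alpha^*|^2dr.$$
Since $N\le1$, localisation gives $\mathbb E^*\|\alpha^*\|_Z^2\le-2\log u_0$. The stochastic integral thus has mean zero, and the cost is
$$\mathbb E^*\big[-2\log\Theta+\|\alpha^*\|_Z^2\big]=-2\log u_0.\qquad∎$$

## 7. Sharpness

**The exponent and the logarithm.** The following example is classical (see [23]). Take $d=1$, $b(x)=x^{-1}1_{\{x\ne0\}}$ and $X_0=0$. The three-dimensional Bessel process driven by $W$ is a solution. So is the negative of the one driven by $-W$. Choosing between them by a coin toss gives a solution that is not strong.

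All three solutions satisfy $\mathbb E\int_0^1|b(X_t)|^pdt<\infty$ for every $p<2$. By scaling and the ergodic theorem,
$$\frac1{\log(1/s)}\int_s^1|b(X_t)|^2dt\to1\quad\text{in }L^1.$$
So the exponent in (2) cannot be lowered, and $\kappa_d$ cannot be replaced by 1. Adding Brownian coordinates gives the same conclusions in every dimension.

**The Markov structure** cannot be dropped, by Tsirelson's example [8].

**Ellipticity** cannot be dropped, even for bounded drifts in the range of $\sigma$. The following variant of Tsirelson's example uses a resting coordinate as memory.

Let $t_k=2^{-4^k}$, $I_k=(t_{k+1},t_k]$ and $\Delta_k=|I_k|$. In $\mathbb R^2$, with scalar $W$, consider
$$dX=\sigma(t)\big(\alpha(t,X)\,dt+dW\big),\qquad X_0=0,\quad t\le t_0.$$
On $I_k$, let $\sigma$ be the first or second basis vector, according to the parity of $k$. On the same interval let $\alpha=\lfloor x'/\Delta_{k+1}\rfloor\bmod2$, where $x'$ is the resting coordinate. Girsanov's theorem gives a weak solution.

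Let $\xi_k$ be the value at $t_k$ of the coordinate that moves on $I_k$. Let $\omega_k$ be the increment of $W$ over $I_k$. Put
$$s_k=(-1)^{\lfloor\xi_k/\Delta_k\rfloor},\qquad\chi_k=(-1)^{\lfloor\omega_k/\Delta_k\rfloor}.$$
Then $\xi_k=\xi_{k+2}+\Delta_k1_{\{s_{k+1}=-1\}}+\omega_k$, and $\omega_k$ is independent of $\xi_{k+2}$. Hence
$$\mathbb P(s_k\ne s_{k+1}\chi_k)\le C\,\mathbb E|\xi_{k+2}|/\Delta_k\le Ct_k^7.$$
Fix $k$ so large that $\mathbb P(s_k\ne s_n\chi_k\cdots\chi_{n-1})\le\frac14$ for all $n>k$.

Let $\mathcal G_n$ be generated by the increments of $W$ after $t_{n-1}$. The sign $\chi_{n-1}$ is centred and independent of $(s_n,\mathcal G_n)$. So $\mathbb E\big|\mathbb E[s_k\mid\mathcal G_n]\big|\le\frac12$. Letting $n\to\infty$ shows that the sign $s_k$ is not a function of $W$. No solution is strong.
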